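# Finite generation of BRST reductions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be the relative BRST reduction of a system of $\beta\gamma$-fields and free fermions by a reductive group. We prove that $V$ is finitely strongly generated whenever the zero fiber of the moment map contains a closed orbit whose stabilizer is abelian and acts trivially on the fermions. This settles the finite generation problem for the chiral algebras of $\mathcal N=4$ Yang–Mills theory with any gauge group, of conformal SQCD, of affine quiver theories, and of class $\mathcal S$ of type $A_1$ in every genus. All twisted Zhu algebras of these vertex superalgebras are therefore Noetherian. We also prove, with no assumption on stabilizers, the associated graded form of the Higgs branch conjecture.

## 1. Introduction

Let $G$ be a connected reductive group over $\mathbb C$ with Lie algebra $\mathfrak g$. Let $M$ be a symplectic and $U$ an orthogonal finite-dimensional representation of $G$ such that
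$$\operatorname{tr}_M(xx')=\operatorname{tr}_U(xx')+2\operatorname{tr}_{\mathfrak g}(xx'),\qquad x,x'\in\mathfrak g. \tag{1.1}$$
Denote by $\mathcal S(M)$ the $\beta\gamma$-system on $M$ and by $\Psi(U)$ the free fermions on $U$. The relative BRST cohomology
$$V(G,M,U)=H^{\frac\infty2+\bullet}\bigl(\widehat{\mathfrak g},\mathfrak g;\mathcal S(M)\otimes\Psi(U)\bigr)$$
is a conformal vertex superalgebra. For $U=0$, it is the chiral algebra attached in [BL+] to the four-dimensional $\mathcal N=2$ superconformal gauge theory with gauge group $G$ and matter $M$. Reductions with fermions occur on boundaries of three-dimensional theories [CG] and in the chiralization of quiver varieties [CSYZ]. Let $\mu\colon M\to\mathfrak g^*$ be the moment map and $Y=\mu^{-1}(0)_{\mathrm{red}}$. The variety $X=Y/\!\!/G$ is called the *Higgs branch*.

It has been expected since [BL+] that the four-dimensional chiral algebras are finitely strongly generated; see also [BR]. In [BL+], finite lists of generators are conjectured for $\mathcal N=4$ Yang–Mills theory and for SQCD. The cochain complex is a reductive orbifold of free fields, and such orbifolds are finitely strongly generated by the work of Linshaw and Creutzig [Li, CL]. This property does not pass to subalgebras, so it gives no control of the cohomology. To our knowledge, finite generation was available only for particular reductions, such as those identified with simple affine vertex algebras in [Ar]. Algebras expected to agree with the $\mathcal N=4$ reductions of type $A$ are constructed from Hilbert schemes in [AKM].

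We consider the following condition.

$(\star)$ *There is $y\in Y$ with closed $G$-orbit whose stabilizer $G_y$ is abelian and acts trivially on $U$.*

For $U=0$, it says that the unbroken gauge group is abelian in some Higgs vacuum.

**Theorem A** (Theorem 5.3). *If $(\star)$ holds, then $V(G,M,U)$ is finitely strongly generated.*

We assume neither flatness of $\mu$ nor vanishing of the cohomology in non-zero degrees.

**Theorem B** (Theorem 7.1). *The chiral algebras of the following theories are finitely strongly generated:*

1. *$\mathcal N=4$ Yang–Mills theory with any semisimple gauge group;*
2. *conformal SQCD with gauge group $SL_n$, $Sp_{2n}$ or $SO_n$;*
3. *the affine quiver theories of type $ADE$;*
4. *the class $\mathcal S$ theories of type $A_1$, for any genus and any number of punctures.*

**Theorem C** (Theorem 7.2). *If $(\star)$ holds, then every twisted Zhu algebra of $V(G,M,U)$ is finitely generated and Noetherian.*

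Part of our proof resembles the method by which Genra [Ge], extending De Sole and Kac [DK], commutes twisted Zhu functors with BRST cohomology. One introduces an auxiliary filtration for which the differential is *almost linear*, and reads off free generators of the cohomology from the linear part. The differential of a gauge theory has no linear part. We create one by translating the $\beta\gamma$-fields by $y/\epsilon$, so that $y$ plays the role of the nilpotent element in the Drinfeld–Sokolov reduction. This embeds $V(G,M,U)$ into an $\epsilon$-adic free field space. There, the vectors orthogonal to all normally ordered products satisfy differential equations which reduce to finitely many variables. Since the Weyl algebra is Noetherian, finitely many of the equations suffice.

Expansions around a Higgs vacuum appear in the free field realizations of [BMR, AKM]. The positivity argument in Lemma 4.3 is a low-degree instance, with fermions added, of the Hodge theory of Beem and Garner [BG].

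Let $R(V)=V/C_2(V)$ be Zhu's Poisson superalgebra of $V=V(G,M,U)$. The Higgs branch conjecture of [BR] asserts that $R(V)$ modulo nilpotents is $\mathbb C[X]$. Counting free fields gives a filtration on $R(V)$; see Section 6.2.

**Theorem D** (Theorem 6.4). *For every $(G,M,U)$ satisfying (1.1), there is a canonical surjection $R(V)\to\mathbb C[X]$, and the kernel of $\operatorname{gr}R(V)\to\mathbb C[X]$ is the nilradical.*

We do not prove the Higgs branch conjecture for $R(V)$ itself. We also do not identify the generators in Theorem A, and we do not know whether $(\star)$ can fail when $U=0$.

Section 2 recalls self-duality and the BRST complex. Section 3 gives a criterion for finite generation. In Section 4 we construct cocycles from harmonic polynomials, and in Section 5 we prove Theorem A. Section 6 contains the proof of Theorem D, and Section 7 those of Theorems B and C.

## 2. Self-duality of BRST reductions

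### 2.1. Self-dual vertex superalgebras

Let $V=\bigoplus_{\Delta\in\frac12\mathbb Z_{\ge0}}V_\Delta$ be a conformal vertex superalgebra with $V_0=\mathbb C|0\rangle$ and $\dim V_\Delta<\infty$. Set $V_+=\bigoplus_{\Delta>0}V_\Delta$. Homogeneous vectors are homogeneous for both the conformal weight $\Delta_a$ and the parity $p(a)$. We write $a_n=a_{(n+\Delta_a-1)}$. We call $V$ *self-dual* if it has a non-degenerate bilinear form such that
$$(a_nv,w)=(-1)^{p(a)p(v)}e^{\pi\sqrt{-1}\Delta_a}\sum_{j\ge0}\frac1{j!}\bigl(v,(L_1^ja)_{-n}w\bigr). \tag{2.1}$$
For a set $\mathcal G$ of homogeneous vectors of $V_+$, define a graded subspace
$$\Omega(\mathcal G)=\{w\in V\mid a_nw=0\text{ for all }a\in\mathcal G,\ n\ge\Delta_a\}.$$
We write $\Omega(V_+)$ when $\mathcal G$ consists of all homogeneous vectors of $V_+$.

**Lemma 2.1.** *Let $V$ be self-dual.*

1. *$V$ is simple and $\Omega(V_+)=\mathbb C|0\rangle$.*
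2. *If $\Omega(\mathcal G)=\mathbb C|0\rangle$ for a finite set $\mathcal G$, then $V$ is finitely strongly generated.*

*Proof.* (1) Let $0\ne w\in V_\Delta$ with $\Delta>0$. Choose a homogeneous $a\in V_\Delta$ with $(a,w)\ne0$. Since $a=a_{-\Delta}|0\rangle$, (2.1) shows that $(L_1^ja)_\Delta w$ is a non-zero multiple of $|0\rangle$ for some $j$. Then $L_1^ja$ lies in $V_+$ and has weight at most $\Delta$. Both assertions follow.

(2) Let $V'$ be the sum of the spaces $(L_1^ja)_{-n}V$ over $a\in\mathcal G$, $j\ge0$ and $n\ge\Delta_a$. By (2.1), any vector orthogonal to $V'$ lies in $\Omega(\mathcal G)$. Hence $V'=V_+$. Each of these operators has the form $(L_1^ja)_{(-k)}$ with $k\ge1$. By induction on the weight, the finitely many non-zero vectors $L_1^ja$ strongly generate $V$. ∎

### 2.2. The BRST complex

Let $F$ be the vertex superalgebra freely generated by even fields $\phi_m$ and odd fields $\psi_u,b_x,c^\xi$, depending linearly on $m\in M$, $u\in U$, $x\in\mathfrak g$ and $\xi\in\mathfrak g^*$. The non-zero brackets are determined by
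$$[\phi_m{}_\lambda\phi_{m'}]=\langle m,m'\rangle,\qquad[\psi_u{}_\lambda\psi_{u'}]=(u,u'),\qquad[b_x{}_\lambda c^\xi]=\xi(x).$$
The standard conformal vector $L$ gives the generators weights $\frac12,\frac12,1,0$. As a superspace, $F$ is the polynomial superalgebra in the creation modes $e_{(-k)}$, $k\ge1$, of the generators $e$. We identify the polynomials in the $\phi_{m(-1)}$ with $\mathbb C[M]$ by $\phi_m=\langle m,\cdot\rangle$.

Let $\mu_x\in\mathbb C[M]$ and $\nu_x\in\Psi(U)$ be the quadratic elements with $\mu_{x(0)}\phi_m=\phi_{xm}$ and $\nu_{x(0)}\psi_u=\psi_{xu}$. The $\mu_x$ are the components of $\mu$. The currents $\mu_x$ and $\nu_x$ have levels $-\frac12\operatorname{tr}_M$ and $\frac12\operatorname{tr}_U$. Put $J_x=\mu_x+\nu_x$. For a basis $\{x_\alpha\}$ of $\mathfrak g$, write $J_\alpha,\mu_\alpha,\nu_\alpha,b_\alpha$ for the corresponding fields, and $c^\alpha$ for those of the dual basis. Set
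$$Q=\sum_\alpha J_\alpha c^\alpha-\frac12\sum_{\alpha,\beta}:b_{[x_\alpha,x_\beta]}c^\alpha c^\beta:,\qquad d=Q_{(0)}.$$
By (1.1), $d^2=0$ and $dL=0$ [FGZ]. Moreover,
$$db_x=J_x+\sum_\alpha:b_{[x,x_\alpha]}c^\alpha:, \tag{2.2}$$
and $[d,b_{x(0)}]$ is the natural action of $x$ on $F$.

The joint kernel $F^\sharp$ of the $b_{x(0)}$ is the subalgebra generated by $\phi,\psi,b,\partial c$. The relative complex is $C=(F^\sharp)^G$, and $V(G,M,U)=H(C,d)$.

**Lemma 2.2.** *$V(G,M,U)$ is self-dual.*

*Proof.* The algebra $F^\sharp$ is a tensor product of $\beta\gamma$-systems, free fermions and symplectic fermions, so it is self-dual. Its form is $G$-invariant and $G$ is reductive, so $C$ is self-dual. Taking $v=|0\rangle$ in (2.1) expresses the form through $L_1$ and the $n$-th products. Since $d$ is an odd derivation commuting with $L_0$ and $L_1$, we get $(da,w)=\pm(a,dw)$. The weight spaces are finite-dimensional, so $\operatorname{Im}d$ is the orthogonal complement of $\operatorname{Ker}d$. ∎

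## 3. A criterion for finite generation

Let $\mathcal B$ be a polynomial ring in finitely many variables and $\mathcal D$ its Weyl algebra. Let $\mathcal D_{\le j}$ be the span of the products of at most $j$ variables and partial derivatives. Fix an integer $\kappa\ge1$. For vector spaces $E,E'$, set
$$\mathcal A(E,E')=\prod_{j\ge0}\epsilon^j\,\mathcal D_{\le\kappa j}\otimes\operatorname{Hom}(E,E').$$
Its elements map $(\mathcal B\otimes E)((\epsilon))$ to $(\mathcal B\otimes E')((\epsilon))$. These classes of operators are closed under composition, and their constant terms lie in $\operatorname{Hom}(E,E')$.

The ring $\mathcal R=\mathcal A(\mathbb C,\mathbb C)$ is left Noetherian. Indeed, it is complete for the order in $\epsilon$, and its associated graded ring $\bigoplus_j\epsilon^j\mathcal D_{\le\kappa j}$ is a filtered deformation of a finitely generated commutative algebra. Since $\epsilon$ is central, $\mathcal R[\epsilon^{-1}]$ is left Noetherian too.

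**Proposition 3.1.** *Let $V$ be self-dual, $E$ a vector space, and $\iota\colon V\to(\mathcal B\otimes E)((\epsilon))$ an injective linear map. Assume the following.*

1. *For all homogeneous $a\in V$ and $n\in\mathbb Z$, there is $\rho(a,n)\in\mathcal A(E,E)[\epsilon^{-1}]$ with $\iota\circ a_{(n)}=\rho(a,n)\circ\iota$.*
2. *There are a finite set $\mathcal G$ of homogeneous vectors of $V_+$, integers $k_a$, and an integer $N\ge\max_{a\in\mathcal G}2\Delta_a$ such that $\epsilon^{k_a}\rho(a,n)\in\mathcal A(E,E)$ for $a\in\mathcal G$ and $n\ge N$. The constant terms of these operators have a finite-dimensional joint kernel $E_0\subset E$.*

*Then $V$ is finitely strongly generated.*

*Proof.* Let $E'$ be the direct product of copies of $E$ indexed by $a\in\mathcal G$ and $n\ge N$. Since each $\mathcal D_{\le\kappa j}$ is finite-dimensional, the operators in (2) assemble into one element $P\in\mathcal A(E,E')$. Its constant term $P_0$ has kernel $E_0$. Choose a projection $\Pi\colon E\to E_0$ and a linear map $\Theta\colon E'\to E$ with $\Theta P_0=1-\Pi$. Then
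$$\Theta P=1-\Pi+T,$$
where $T\in\mathcal A(E,E)$ has no constant term. In particular, $1+T$ is invertible in $\mathcal A(E,E)$.

Let $w\in\Omega(\mathcal G)$. Then $P\iota(w)=0$, and therefore
$$\iota(w)=(1+T)^{-1}\Pi\iota(w). \tag{3.1}$$
For homogeneous $a\in V_+$, $n\ge2\Delta_a-1$ and $\lambda\in E^*$, put
$$P_{a,n,\lambda}=\lambda\circ\rho(a,n)\circ(1+T)^{-1}\big|_{E_0}\in\mathcal R[\epsilon^{-1}]\otimes E_0^*.$$
By (3.1),
$$\lambda\bigl(\iota(a_{(n)}w)\bigr)=P_{a,n,\lambda}\bigl(\Pi\iota(w)\bigr)\quad\text{in }\mathcal B((\epsilon)). \tag{3.2}$$
The left module $\mathcal R[\epsilon^{-1}]\otimes E_0^*$ is Noetherian. Hence the submodule generated by all $P_{a,n,\lambda}$ is generated by finitely many of them, say $P_{a^i,n_i,\lambda_i}$ for $1\le i\le s$.

Set $\mathcal G'=\mathcal G\cup\{a^1,\dots,a^s\}$ and let $w\in\Omega(\mathcal G')$. By (3.2), these generators kill $\Pi\iota(w)$, so every $P_{a,n,\lambda}$ does. By (3.2) and the injectivity of $\iota$, we get $w\in\Omega(V_+)$. Lemma 2.1 completes the proof. ∎

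## 4. Cocycles from harmonic polynomials

### 4.1. Harmonic polynomials

Let $K\subset G$ be a maximal compact subgroup with Lie algebra $\mathfrak k$. From now on, $\{x_\alpha\}$ is an orthonormal basis of $\mathfrak k$ for an invariant inner product. The image of $K$ lies in a maximal compact subgroup of $Sp(M)$. Thus there is an antilinear map $\sigma$ on $M$, commuting with $K$, such that
$$\sigma^2=-1,\qquad\langle\sigma m,\sigma m'\rangle=\overline{\langle m,m'\rangle},\qquad\langle\sigma m,m\rangle>0\quad(m\ne0).$$
The rule $\phi_{m(-n-1)}^\dagger=\phi_{\sigma m(n)}$ for $n\ge0$ defines a positive definite $K$-invariant Hermitian form $(\cdot|\cdot)$ on $\mathcal S(M)$. Note that $\phi_{m(n)}^\dagger=-\phi_{\sigma m(-n-1)}$ for $n\geq 0$.

Write $\mu_{\alpha(-1)}=A_\alpha+B_\alpha$, where $A_\alpha$ is multiplication by the polynomial $\mu_\alpha$, and $B_\alpha$ collects the terms $\phi_{(-n-2)}\phi_{(n)}$ with $n\ge0$. Since $x_\alpha$ commutes with $\sigma$, the tensor $\mu_\alpha\in S^2M$ is $\sigma$-invariant. Therefore
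$$\mu_{\alpha(1)}=A_\alpha^\dagger-B_\alpha^\dagger. \tag{4.1}$$
The operators $B_\alpha^\dagger$ kill $\mathbb C[M]$. Define the space of *harmonic polynomials* by
$$\mathcal H=\{f\in\mathbb C[M]\mid A_\alpha^\dagger f=0\text{ for all }\alpha\}.$$
It is the orthogonal complement of the ideal $(\mu)$. Hence
$$\mathbb C[M]=\mathcal H\oplus(\mu) \tag{4.2}$$
as graded $G$-modules.

**Lemma 4.1.** *Every $G$-invariant vector of the form $f$, $\sum_if_i\psi_{u_i}$ or $\sum_\alpha f_\alpha\partial c^\alpha$, with harmonic coefficients, is a cocycle of $C$.*

*Proof.* Let $I_c$ be the ideal of the polynomial superalgebra $F$ generated by the $c^\alpha_{(-1)}$. Since $dC\subset C$ and $C\cap I_c=0$, it suffices to compute modulo $I_c$. On $\mathcal S(M)\otimes\Psi(U)$ we have
$$d=\sum_\alpha\sum_{n\ge0}c^\alpha_{(-n-1)}J_{\alpha(n)}.$$
For $f\in\mathcal H$, the vectors $f$ and $f\psi_u$ are killed by $J_{\alpha(n)}$ for all $n\ge1$. Finally, $d\partial c^\alpha\in I_c$, since $dc^\alpha$ is quadratic in the fields $c$. ∎

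### 4.2. Syzygies of the moment map

A *syzygy* is an element $f=\sum_\alpha f^\alpha\otimes x_\alpha\in\mathbb C[M]\otimes\mathfrak g$ with $\sum_\alpha\mu_\alpha f^\alpha=0$. It is *trivial* if $f^\alpha=\sum_\beta\mu_\beta s^{\beta\alpha}$ for a skew-symmetric matrix of polynomials $(s^{\beta\alpha})$.

**Lemma 4.2.** *If $f\in\mathbb C[M]\otimes\mathfrak g$ is $G$-invariant, then*
$$\sum_\alpha[\mu_{\beta(1)},\mu_{\alpha(-1)}]f^\alpha=-\frac12\sum_\alpha\operatorname{tr}_U(x_\beta x_\alpha)f^\alpha.$$

*Proof.* The commutator equals $\mu_{[x_\beta,x_\alpha](0)}-\frac12\operatorname{tr}_M(x_\beta x_\alpha)$. Invariance gives
$$\sum_\alpha\mu_{x(0)}f^\alpha\otimes x_\alpha=\sum_\gamma f^\gamma\otimes[x_\gamma,x].$$
Hence $\sum_\alpha\mu_{[x_\beta,x_\alpha](0)}f^\alpha=\sum_\gamma\operatorname{tr}_{\mathfrak g}(x_\gamma x_\beta)f^\gamma$. Now apply (1.1). ∎

**Lemma 4.3.** *Let $f$ be a $G$-invariant syzygy orthogonal to all trivial syzygies. Then $\sum_\alpha f^\alpha b_\alpha$ is a cocycle of $C$.*

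*Proof.* The hypotheses say that $\sum_\alpha A_\alpha f^\alpha=0$ and $A_\alpha^\dagger f^\beta=A_\beta^\dagger f^\alpha$. Pair the identity of Lemma 4.2 with $f^\beta$ and sum over $\beta$. Using (4.1), we obtain
$$-\Bigl\|\sum_\alpha B_\alpha f^\alpha\Bigr\|^2-\sum_{\alpha,\beta}\|A_\beta^\dagger f^\alpha\|^2=-\frac12\sum_{\alpha,\beta}\operatorname{tr}_U(x_\beta x_\alpha)(f^\beta|f^\alpha).$$
The form $-\operatorname{tr}_U$ is positive semidefinite on $\mathfrak k$, and its kernel acts trivially on $U$. Thus the right side is non-negative, and all three terms vanish. Consequently every $f^\alpha$ is harmonic, $\sum_\alpha B_\alpha f^\alpha=0$, and $\sum_\alpha f^\alpha\otimes\nu_\alpha=0$. By (2.2), modulo $I_c$ we have
$$d\sum_\alpha b_{\alpha(-1)}f^\alpha\equiv\sum_\alpha J_{\alpha(-1)}f^\alpha-\sum_{\alpha,\beta}b_{\alpha(-1)}c^\beta_{(-2)}A_\beta^\dagger f^\alpha=0.$$
As in Lemma 4.1, this suffices. ∎

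### 4.3. Choice of a vacuum

Let $y\in Y$ have closed orbit. Then $G_y$ is reductive and $\mathfrak gy\subset M$ is isotropic. Choose $G_y$-stable decompositions
$$\mathfrak g=\mathfrak g_y\oplus\mathfrak m,\qquad M=S\oplus\mathfrak gy\oplus\mathfrak n,$$
where $\mathfrak n$ is isotropic and dual to $\mathfrak gy$, and $S$ is orthogonal to both. We write $\mathfrak g^*=\mathfrak g_y^*\oplus\mathfrak m^*$ accordingly.

We use the symplectic slice theorem [Lo]. It states that a saturated analytic neighborhood of $Gy$ is isomorphic, as a Hamiltonian $G$-manifold, to a saturated neighborhood of $G/G_y$ in $G\times^{G_y}(\mathfrak m^*\oplus S)$. The moment map of the latter is $[g,\xi,s]\mapsto g(\xi+\mu_S(s))$, where $\mu_S\colon S\to\mathfrak g_y^*$ is the moment map of $S$.

For the rest of this section and in Section 5, we assume $(\star)$. Among the points satisfying $(\star)$, choose $y$ with $G_y$ minimal under inclusion.

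**Lemma 4.4.** *The group $G_y$ acts trivially on $S$. The values at $y$ of the syzygies form the space $\mathfrak g_y$.*

*Proof.* On the abelian Lie algebra $\mathfrak g_y$, we have $\operatorname{tr}_M=\operatorname{tr}_S+2\operatorname{tr}_{\mathfrak m}$, $\operatorname{tr}_{\mathfrak g}=\operatorname{tr}_{\mathfrak m}$ and $\operatorname{tr}_U=0$. By (1.1), $\operatorname{tr}_S=0$ there. The identity component of $G_y$ is a torus, so it acts trivially on $S$, and $\mu_S=0$. For small $s$, the point $[1,0,s]$ therefore lies in $Y$, has closed orbit, and has stabilizer $(G_y)_s$. Minimality gives the first assertion.

The differential of $\mu_x$ at $y$ is $\phi_{xy}$. Differentiating a syzygy relation at $y$ thus gives $f(y)\in\mathfrak g_y$. Conversely, let $z\in\mathfrak g_y$. The map $[g,\xi,s]\mapsto\operatorname{Ad}(g)z$ is well defined because $G_y$ is abelian. It is a holomorphic syzygy with value $z$ at $y$. The analytic local ring at $y$ is flat over $\mathbb C[M]$, so holomorphic syzygies are generated by polynomial ones. ∎

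Let $\tau$ be the $\mathbb C[\epsilon^{\pm1}]$-linear automorphism of the vertex superalgebra $F[\epsilon^{\pm1}]$ defined by
$$\tau(\phi_m)=\phi_m+\epsilon^{-1}\langle m,y\rangle|0\rangle$$
and fixing the other generators. On $\mathbb C[M]$, it is translation by $y/\epsilon$. Set
$$\begin{aligned}\mathfrak v&=\operatorname{Span}\{\phi_s,\psi_u,b_z,\partial c^\zeta\mid s\in S,\ u\in U,\ z\in\mathfrak g_y,\ \zeta\in\mathfrak g_y^*\},\\ \mathfrak v'&=\operatorname{Span}\{\phi_m,\partial c^\xi\mid m\in\mathfrak gy,\ \xi\in\mathfrak m^*\}.\end{aligned}$$

**Proposition 4.5.** *There are a finite set $\mathcal G$ of homogeneous cocycles of positive weight in $C$, integers $k_a$ and constants $\gamma_a$ such that*
$$\widetilde a:=\epsilon^{k_a}\tau(a)-\gamma_a\epsilon^{-1}|0\rangle\in\ell_a+\mathfrak v'+\epsilon F[\epsilon],\qquad a\in\mathcal G,$$
*where the vectors $\ell_a\in\mathfrak v$ span $\mathfrak v$.*

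*Proof.* Let $\mathcal M$ be a finitely generated $G$-equivariant $\mathbb C[M]$-module, with fiber $\mathcal M(y)$ at $y$. Since $Gy$ is closed and $G$ is reductive, the map
$$\mathcal M^G\to\mathcal M(y)^{G_y} \tag{4.3}$$
is surjective. We apply this to four modules. In each case we pass to homogeneous components, which preserves the spanning property.

First take the ideal of $Gy$. By (4.3), every $\phi_s$ with $s\in S$ is the differential at $y$ of an invariant polynomial. The differential at $y$ of any invariant polynomial is some $\phi_m$ with $m\in S\oplus\mathfrak gy$. The harmonic projection (4.2) changes $m$ by an element of $\mathfrak gy$. If $f\in\mathcal H^G$ has degree $k\ge1$, it is a cocycle by Lemma 4.1, and
$$\epsilon^{k-1}\tau(f)=\epsilon^{-1}f(y)+\phi_m+O(\epsilon).$$
This accounts for the $\phi_s$.

Next take $\mathbb C[M]\otimes U$ and $\mathbb C[M]\otimes\mathfrak g^*$. The harmonic projection does not change values at $y$, and $\epsilon^k\tau(f)=f(y)+O(\epsilon)$ for $f$ of degree $k$. Since $G_y$ acts trivially on $U$ and $\mathfrak g_y^*$, Lemma 4.1 accounts for the $\psi_u$ and the $\partial c^\zeta$.

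Finally take the module of syzygies. By Lemma 4.4, (4.3) and the reductivity of $G_y$, the values at $y$ of invariant syzygies fill $\mathfrak g_y$. Trivial syzygies vanish at $y$, and the projection to their orthogonal complement is $G$-equivariant. Hence Lemma 4.3 accounts for the $b_z$. ∎

## 5. Structure theorem of BRST reductions

### 5.1. An almost linear differential

Let $\mathcal F\subset F$ be the vertex subalgebra generated by $\mathfrak v$. Let $\mathcal K\subset F$ be generated by the $\phi_m,b_x,c^\xi$ with $m\in\mathfrak gy\oplus\mathfrak n$, $x\in\mathfrak m$ and $\xi\in\mathfrak m^*$. The joint kernel of the $b_{z(0)}$, $z\in\mathfrak g_y$, is $\mathcal F\otimes\mathcal K$. By $(\star)$ and Lemma 4.4, $G_y$ acts trivially on $\mathcal F$. Put
$$\mathcal C=(\mathcal F\otimes\mathcal K)^{G_y}=\mathcal F\otimes\mathcal K^{G_y}.$$
This subalgebra is $d$-stable, because $[d,b_{z(0)}]$ is the action of $z$. The map $\tau$ commutes with $G_y$ and with the $b_{z(0)}$, so $\tau(C)\subset\mathcal C[\epsilon^{-1}]$.

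Since $\mu(y)=0$, we have $\tau(J_x)=J_x+\epsilon^{-1}\phi_{xy}$. Hence
$$D:=\epsilon\,\tau d\tau^{-1}=d_0+\epsilon d,\qquad d_0=\Bigl(\sum_\alpha\phi_{x_\alpha y}c^\alpha\Bigr)_{(0)}.$$
The operator $d_0$ is linear on the generators:
$$d_0b_x=\phi_{xy},\qquad d_0\phi_m=\sum_\alpha\langle x_\alpha y,m\rangle c^\alpha,\qquad d_0\psi_u=d_0c^\xi=0.$$
Thus $d_0$ kills $\mathcal F$. On the generators of $\mathcal K$, it induces isomorphisms $\mathfrak m\to\mathfrak gy$ and $\mathfrak n\to\mathfrak m^*$. So $(\mathcal K,d_0)$ is the symmetric superalgebra of an acyclic complex.

Extend the inverses of these isomorphisms to an odd derivation of the polynomial superalgebra $\mathcal K$, and divide it by the polynomial degree in positive degrees. This gives a $G_y$-equivariant operator, and hence an odd operator $h$ on $\mathcal C$. Let $i\colon\mathcal F\to\mathcal C$ be the inclusion and $p\colon\mathcal C\to\mathcal F$ the projection setting the variables of $\mathcal K$ to zero. Then
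$$1-ip=d_0h+hd_0,\qquad pi=1,\qquad h^2=0,\qquad ph=0,\qquad hi=0.$$
By the homological perturbation lemma [Cr], the maps
$$i'=(1+\epsilon hd)^{-1}i,\qquad p'=p(1+\epsilon dh)^{-1}$$
are mutually inverse homotopy equivalences between $(\mathcal C[[\epsilon]],D)$ and $(\mathcal F[[\epsilon]],d')$, where $d'=\epsilon\,p\,d\,i'$.

**Lemma 5.1.** *$d'=0$.*

*Proof.* The vectors $\widetilde a$ of Proposition 4.5 are $D$-cocycles in $\mathcal C[\epsilon]$. Hence so is every
$$w=\widetilde a^{\,1}_{(-n_1)}\cdots\widetilde a^{\,s}_{(-n_s)}|0\rangle,\qquad n_1,\dots,n_s\ge1.$$
Modulo $\epsilon$, the vector $p'w\in\operatorname{Ker}d'$ is the corresponding monomial in the $\ell_a$. These monomials span $\mathcal F$. Thus $\mathcal F[[\epsilon]]=\operatorname{Ker}d'+\epsilon\mathcal F[[\epsilon]]$. It follows that $\operatorname{Im}d'=\epsilon\operatorname{Im}d'$, so $d'=0$. ∎

Write $V=V(G,M,U)$. For cocycles $a,w\in C$, define
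$$\iota([w])=p'\tau(w)\in\mathcal F((\epsilon)),\qquad\rho(a,n)=p'\circ\tau(a)_{(n)}\circ i'.$$

**Lemma 5.2.** *The map $\iota\colon V\to\mathcal F((\epsilon))$ is well defined and injective, and $\iota\circ[a]_{(n)}=\rho(a,n)\circ\iota$.*

*Proof.* By Lemma 5.1, $p'$ kills $D$-coboundaries, so $\iota$ is well defined. The vector $(1-i'p')\tau(w)$ is a coboundary, and $\tau(a)_{(n)}$ supercommutes with $D$. This gives the formula. Hence $\operatorname{Ker}\iota$ is an ideal. We have $\iota|0\rangle=|0\rangle$, and $V$ is simple by Lemmas 2.1 and 2.2. ∎

### 5.2. Finite generation

**Theorem 5.3.** *If $(G,M,U)$ satisfies (1.1) and $(\star)$, then $V(G,M,U)$ is finitely strongly generated.*

*Proof.* We check the hypotheses of Proposition 3.1. Take $\mathcal G$ from Proposition 4.5, and an integer $N\ge1$ with $N\ge2\Delta_a$ for all $a\in\mathcal G$. Write $\mathcal F=\mathcal B\otimes E$, where $\mathcal B$ is the polynomial ring in the $\phi_{s(-k)}$ with $s\in S$ and $1\le k\le N$, and $E$ is the polynomial superalgebra in the remaining variables. The Weyl algebra $\mathcal D$ is generated by the $\phi_{s(n)}$ with $-N\le n<N$.

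Suppose that every monomial of a vector of $F$ has at most $k$ factors $\phi$. Then each mode of this vector has degree at most $k$ in $\mathcal D$, with coefficients acting on the other variables. In particular, $d$ has degree at most $2$. The maps $h,i,p$ have degree $0$. Thus the coefficients of $\epsilon^j$ in $i'$ and $p'$ have degree at most $2j$.

Choose $\kappa\ge2$ bounding the number of factors $\phi$ in all $a\in\mathcal G$. For any cocycle $a$, the vector $\tau(a)$ is a Laurent polynomial in $\epsilon$. Hence $\epsilon^k\rho(a,n)\in\mathcal A(E,E)$ for large $k$. With Lemma 5.2, this gives (1).

Let $a\in\mathcal G$ and $n\ge N$. Then
$$\epsilon^{k_a}\rho(a,n)=p'\,\widetilde a_{(n)}\,i'.$$
The constant term of $\widetilde a_{(n)}$ has degree $0$ in $\mathcal D$, because $n\ge N$. Its other coefficients have degree at most $\kappa$. So $\epsilon^{k_a}\rho(a,n)$ belongs to $\mathcal A(E,E)$, and its constant term is $(\ell_a)_{(n)}$.

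The $\ell_a$ span $\mathfrak v$. Therefore these constant terms span the partial derivatives with respect to all even variables of $E$ and all but finitely many odd ones. Their joint kernel is a finite-dimensional exterior algebra. This gives (2). ∎

## 6. Associated varieties

In this section we do not assume $(\star)$.

### 6.1. Invariant functions on arc spaces

Let $\mathbb C[JY]$ be the differential algebra of functions on the arc space of $Y$. It is graded by the number of derivatives, which we call the *order*. Let $A\subset\mathbb C[JY]_{\mathrm{red}}$ be a graded differential subalgebra that contains $\mathbb C[X]$ and consists of $\mathfrak g[t]$-invariants. Such invariants need not come from the arc space of $X$; see [LSS].

Below, $\mathbb K$ denotes an algebraically closed differential field over $\mathbb C$. Each $y\in Y(\mathbb K)$ defines a differential homomorphism $A\to\mathbb K$, $v\mapsto v(y)$. Let $\pi\colon Y\to X$ be the quotient map.

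**Lemma 6.1.** *The value $v(y)$ depends only on $\pi(y)\in X(\mathbb K)$.*

*Proof.* The arc group of $G$ is connected, so $v(gy)=v(y)$ for $g\in G(\mathbb K)$. By the Hilbert–Mumford theorem [Ke], there are $g\in G(\mathbb K)$ and a cocharacter $\lambda$ defined over $\mathbb C$ such that $y_0=\lim_{t\to0}\lambda(t)gy$ lies in the unique closed orbit over $\pi(y)$. For $t\in\mathbb C^*$, the value $v(\lambda(t)gy)$ is a polynomial in $t$ with constant term $v(y_0)$. It is also equal to $v(y)$. ∎

**Lemma 6.2.** *Consider non-archimedean absolute values that are trivial on $\mathbb C$.*

1. *If a valued differential field satisfies $|\partial a|\le2|a|$ for all $a$, then so does the algebraic closure of its completion.*
2. *If $\mathcal O$ is the valuation ring of an algebraically closed valued field, then $Y(\mathcal O)\to X(\mathcal O)$ is surjective.*

*Proof.* (1) The derivation and the bound extend to the completion. In residue characteristic zero, every finite extension of a complete field lies in a tower of unramified extensions and totally ramified radical extensions. Each step has an orthogonal basis $1,b,\dots,b^{n-1}$, so it suffices to bound $\partial b$. In the unramified case, differentiate the minimal polynomial of $b$, whose derivative at $b$ is a unit. If $b^n=a$, use $\partial b/b=\partial a/(na)$.

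(2) Given a point of $X(\mathcal O)$, let $B$ be $\mathbb C[Y]\otimes_{\mathbb C[X]}\mathcal O$ modulo torsion. By the Reynolds operator, $\mathcal O$ is a direct summand of $B$. Thus $B$ is faithfully flat and of finite type, hence finitely presented [Na]. By [EGA, 17.16.2], it has a quasi-finite faithfully flat quasi-section. Since $\mathcal O$ is henselian with algebraically closed fraction field, this yields a section. ∎

The next proof uses a valuative form of the idea behind Levi's low power theorem [Le].

**Proposition 6.3.** *Every differential homomorphism $\chi\colon A\to\mathbb K$ is evaluation at a point of $Y(\mathbb K)$.*

*Proof.* For a closed subset $Z\subset X$, put $Y_Z=\pi^{-1}(Z)$, and let $A_Z$ be the image of $A$ in $\mathbb C[JY_Z]_{\mathrm{red}}$. We prove the assertion for $A_Z$ by Noetherian induction on $Z$. Since $\pi$ is surjective, we can choose $f\in\mathbb C[X]$ such that $Z^\circ=Z\cap\{f\ne0\}$ is non-empty and irreducible, and has a finite étale cover $Z_1$ that lifts to $Y$. Put $Z'=Z\setminus Z^\circ$.

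*Case 1: $\chi(f)\ne0$.* Pull $v\in A_Z$ back to $JZ_1$, and let $\bar v\in\mathbb C[JZ^\circ]$ be its normalized trace along the finite étale map $JZ_1\to JZ^\circ$. By Lemma 6.1, $v(y)=\bar v(\pi(y))$ whenever $f(y)\ne0$. For large $n$, $f^n\bar v$ is a differential polynomial $P$ in elements of $\mathbb C[X]$. Then $f(f^nv-P)$ vanishes at all differential points of $Y_Z$. Minimal primes of a differential $\mathbb C$-algebra are differential, so $f(f^nv-P)=0$ in $A_Z$. Hence $\chi$ is evaluation at any point lying over $\chi|_{\mathbb C[X]}$.

*Case 2: $\chi(f)=0$.* By induction, it suffices to show that $\chi$ factors through $A_{Z'}$. Suppose that $v\in A_Z$ is homogeneous of order $m$, vanishes in $A_{Z'}$, and has $\chi(v)\ne0$. For some $n\ge1$, there is an identity
$$v^n=\sum_kr_k\,\partial^kf\quad\text{in }\mathbb C[JY_Z]_{\mathrm{red}}, \tag{6.1}$$
where $r_k$ has order $nm-k$.

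Choose a minimal prime $\mathfrak q$ of $A_Z$ contained in $\mathfrak p=\operatorname{Ker}\chi$. It is the contraction of a minimal, hence differential, prime of $\mathbb C[JY_Z]_{\mathrm{red}}$. Since $v\notin\mathfrak q$, (6.1) gives $f\notin\mathfrak q$. Let $\mathcal O'$ be a valuation ring dominating $(A_Z/\mathfrak q)_{\mathfrak p}$. Put $l=nm+1$, and let $t$ generate the ideal of $\mathcal O'$ generated by the $\partial^kf$ with $k<l$. Then $t$ is a non-zero non-unit, and $v$ is a unit. The formula
$$|a|=\inf\{2^{-lr/s}\mid r\ge0,\ s\ge1,\ a^s\in t^r\mathcal O'\}$$
defines a multiplicative non-archimedean seminorm on $\mathcal O'$. It is bounded by $1$, and $|t|=2^{-l}$, $|v|=1$.

By the Gauss lemma applied to Taylor series,
$$\|a\|=\max_{k\ge0}2^{-k}|\partial^ka|$$
is a multiplicative seminorm on $A_Z$. It satisfies
$$\|a\|\le1,\qquad\|\partial a\|\le2\|a\|,\qquad\|v\|=1,\qquad0<\|f\|\le2^{-l}.$$
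Let $\mathbb K'$ be the algebraic closure of the completed fraction field of $A_Z/\operatorname{Ker}\|\cdot\|$. Case 1 applies to $A_Z\to\mathbb K'$. By Lemma 6.2 (2), this homomorphism is evaluation at a point $y$ with coordinates of norm at most $1$. By Lemma 6.2 (1), a function of order $j$ has norm at most $2^j$ at $y$. Evaluating (6.1) at $y$, we obtain
$$1=\|v\|^n\le2^{nm}\|f\|\le2^{nm-l}<1,$$
a contradiction. ∎

### 6.2. The Higgs branch

Filter $F$ by giving all creation modes of $\phi,\psi,b,c$ the degrees $1,1,2,0$, respectively. A contraction lowers the degree by $2$. Hence $\operatorname{gr}F$ is a supercommutative differential algebra, and $d$ induces a derivation $d_{\mathrm{cl}}$ of it. We give $V=V(G,M,U)$ and $R(V)$ the induced filtrations.

**Theorem 6.4.** *There is a canonical surjection $R(V)\to\mathbb C[X]$. The kernel of the induced map $\operatorname{gr}R(V)\to\mathbb C[X]$ is the nilradical.*

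*Proof.* The algebra $R(F)$ is the polynomial superalgebra in $\phi,\psi,b,c$. Setting the odd variables to zero and restricting to $Y$ gives a homomorphism to $\mathbb C[Y]$ that kills the image of $d$. It induces $R(V)\to\mathbb C[X]$, which is surjective by (4.2) and Lemma 4.1. In conformal weight $\Delta$, the filtration degree is at most $2\Delta$, and the map kills the elements of smaller degree. So it also induces a surjection from $\operatorname{gr}R(V)$.

Let $\mathcal Z\subset\operatorname{gr}C$ be the differential subalgebra spanned by the symbols of cocycles. Then
$$d_{\mathrm{cl}}(\operatorname{gr}C)\subset\mathcal Z\subset\operatorname{Ker}d_{\mathrm{cl}},$$
and $\operatorname{gr}V$ is a quotient of $\mathcal Z/d_{\mathrm{cl}}(\operatorname{gr}C)$. For $w\in\mathcal Z$, let $w_0$ be obtained by setting the odd variables to zero. Let $A\subset\mathbb C[JY]_{\mathrm{red}}$ consist of the restrictions of the $w_0$.

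The part of the equation $d_{\mathrm{cl}}w=0$ that is linear in the odd variables shows that $w_0|_{JY}$ is $\mathfrak g[t]$-invariant. By Lemma 4.1, $A$ contains $\mathbb C[X]$. It is graded by conformal weight and by degree, hence by order. Thus Proposition 6.3 applies to $A$.

Suppose that $w\in\mathcal Z$ maps to zero in $A$. Then $w_0^n=\sum_{\alpha,k}r^{\alpha,k}\partial^k\mu_\alpha$ for some $n$ and some $r^{\alpha,k}\in\mathbb C[JM]$. By averaging, we may assume that $w'=\sum r^{\alpha,k}\partial^kb_\alpha$ is $G$-invariant. The element $w^n-d_{\mathrm{cl}}w'$ lies in the ideal generated by the odd variables, so it is nilpotent. Hence $w$ is nilpotent in $\operatorname{gr}V$.

It follows that each homomorphism $\operatorname{gr}R(V)\to\mathbb C$ comes from a homomorphism $A\to\mathbb C$ killing all derivatives. Apply Proposition 6.3 to $\mathbb K=\mathbb C$ with the zero derivation. The homomorphism is evaluation at a constant arc, so it factors through $\mathbb C[X]$. Since $\operatorname{gr}R(V)$ has countable dimension, its homomorphisms to $\mathbb C$ detect all non-nilpotent elements. ∎

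## 7. Applications

### 7.1. Four-dimensional gauge theories

**Theorem 7.1.** *The vertex superalgebra $V(G,M,0)$ is finitely strongly generated in each of the following cases.*

1. *$G$ is semisimple and $M=\mathfrak g\oplus\mathfrak g^*$.*
2. *$(G,M)$ is $(SL_n,\,T^*\operatorname{Hom}(\mathbb C^{2n},\mathbb C^n))$, $(Sp_{2n},\,\mathbb C^{2n}\otimes\mathbb C^{4n+4})$ or $(SO_n,\,\mathbb C^n\otimes\mathbb C^{2n-4})$.*
3. *$M$ is the space of representations of dimension $n\delta$ of a doubled affine $ADE$ quiver with minimal imaginary root $\delta$, and $G=\prod_iSL_{n\delta_i}$.*
4. *$G$ has one factor $SL_2$ for each internal edge of a trivalent graph, and $M$ has one summand $\mathbb C^2\otimes\mathbb C^2\otimes\mathbb C^2$ for each vertex. Loops and external legs are allowed.*

*Proof.* In each case (1.1) is the standard conformality condition. By Theorem 5.3, it remains to verify $(\star)$.

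(1) Take $y=(x,0)$ with $x$ regular semisimple. Its orbit is closed and its stabilizer is a maximal torus.

(2) For $SL_n$, take $y=(q,0)$ with $q$ surjective. For $Sp_{2n}$, take $y=\sum_{i=1}^{2n}e_i\otimes e_i'$, where the $e_i$ form a basis and the $e_i'$ are linearly independent and span an isotropic subspace. These orbits are closed and free. For $SO_n$, take $y=\sum_{i=1}^{n-2}e_i\otimes e_i'$, where the $e_i$ are orthonormal and the $e_i'$ form a basis of a Lagrangian subspace. The orbit is the closed variety of orthonormal $(n-2)$-frames, and the stabilizer is $SO_2$. In all three cases $\mu(y)=0$.

(3) By the McKay correspondence, the preprojective algebra has infinitely many simple modules of dimension $\delta$. Take the direct sum of $n$ pairwise non-isomorphic ones. Its orbit under $\prod_iGL_{n\delta_i}$ is closed and has a torus as stabilizer. Since $G$ is normal in this group, the $G$-orbit is closed too.

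(4) At each vertex take $e_1^{\otimes3}+e_2^{\otimes3}$, where the standard bases at the two ends of each internal edge are related by $(e_1,e_2)\mapsto(e_2,-e_1)$. The moment map of one leg is a fixed non-zero multiple of $x\mapsto\langle xe_1,e_2\rangle$. The contributions of the two ends of an edge cancel, so $\mu(y)=0$. The real moment map of each leg vanishes, so the orbit is closed [KN]. An element of $G_y$ fixes the moment map of each leg, which is regular semisimple. Hence $G_y$ lies in a maximal torus. ∎

Theorem 5.3 also applies, for any $U$ satisfying (1.1), whenever $Y$ contains a free closed orbit. This includes the reductions with fermions attached to affine Nakajima quiver varieties whose locus of free closed orbits is non-empty.

### 7.2. Twisted Zhu algebras

Let $H=L_0$, and let $g$ be a diagonalizable automorphism of $V=V(G,M,U)$ that commutes with $H$ and has eigenvalues of modulus $1$. Denote by $\operatorname{Zhu}_{g,H}V$ the $(g,H)$-twisted Zhu algebra and by $R_{g,H}(V)$ its Poisson analog [DK, Ge].

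**Theorem 7.2.** *If $(\star)$ holds, then $R_{g,H}(V)$ is finitely generated, and $\operatorname{Zhu}_{g,H}V$ is finitely generated and left and right Noetherian.*

*Proof.* By Theorem 5.3, $R(V)$ is a finitely generated supercommutative algebra, and so it is Noetherian. By [Ge, Section 5], there are surjections
$$R(V)\to R_{g,H}(V)\to\operatorname{gr}\operatorname{Zhu}_{g,H}V,$$
where the Zhu algebra is filtered by conformal weight. This filtration is exhaustive and indexed by $\frac12\mathbb Z_{\ge0}$, so both properties lift from the associated graded algebra. ∎
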